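\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linktoc=all, linkcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\tmf}{\mathrm{tmf}}

\begin{document}

\title{Iterated Suspension and the 2-Primary Exponents of Spheres}
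\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 2-primary torsion in the homotopy groups of $S^{2n+1}$ has exponent $O(2^{3n/2}\log n/n)$.
This improves Selick's bound of 1984 by an unbounded factor, uniformly in the stem.
The main step is to show that the exponent conjectured by Barratt and Mahowald holds after a number of suspensions that depends only on $n$.
We also determine which power maps of a large odd sphere factor through the eightfold suspension: they are the multiples of $64$, although the conjectured exponents grow only by a factor of $16$ in eight dimensions.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
Let $S^{2n+1}$ be an odd sphere, localized at the prime $2$.
This paper concerns the least power of $2$ that annihilates all of its homotopy groups above the bottom one.
We call this number the exponent of $S^{2n+1}$.

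At an odd prime $p$ the exponent is $p^{n}$, by Cohen, Moore and Neisendorfer \cite{CMN,Neisendorfer}.
Their method is to factor the $p$-th power map through the double suspension.
At the prime $2$, James \cite{James} obtained the bound $2^{2n}$, and Selick \cite{Selick} lowered it to $2^{\lceil 3n/2\rceil}$.
To our knowledge no better bound valid in all stems has appeared since.
Barratt and Mahowald conjectured the bound $2^{\varphi(2n)}$, where $\varphi(2n)=n$ for $n\equiv0,3\pmod 4$ and $\varphi(2n)=n+1$ otherwise (see \cite{Selick,Course}).

Our starting point is the work of Li \cite{Li}, who approximates the unstable Adams $E_{2}$ page by retaining the top $k$ Steenrod squares.
In positive degrees the resulting complex $\Lambda_{k}(m)$ is a quotient of $\Lambda(m)/\Lambda(m-k)$, which measures the $k$-fold suspension, and an EHP induction bounds the homological dimension by $k$.
We study the $k$-fold suspension on the homotopy groups themselves.
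There the EHP induction bounds the order of the torsion, and it costs a factor of $64$ for every eight suspensions.
We ask whether this cost can be reduced, and whether the exponent that results from it can be improved.

We prove three results.
First, $2^{\varphi(2n)}$ annihilates the image of $\pi_{2n+1+s}(S^{2n+1})$ in $\pi_{M+s}(S^{M})$ for every $s>0$, where $M$ is explicit and depends only on $n$ (Theorem \ref{thm:finite}).
The Kahn--Priddy theorem gives this for the stable image, but the number of suspensions needed to reach the stable range grows with $s$.
Second, the exponent of $S^{2n+1}$ divides
\[2^{\lceil 3n/2\rceil-2l}\qquad\text{whenever}\qquad 2n+1\geq(4^{l+1}+1)(8l+1)\]
(Corollary \ref{cor:exponent}).
Third, for large odd $m$ the factor $64$ cannot be reduced: the $32$nd power map of $S^{m+8}$ does not factor through $S^{m}$, however often one loops (Corollary \ref{cor:64}).
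So the conjecture cannot be proved by the evident analogue of the odd primary argument, in which multiplication by $16$ would factor through the eightfold suspension.
We do not settle the conjecture, and we do not lower the leading coefficient $3/2$.

The earlier work closest to the first two results is that of Caruso, Cohen, May and Taylor \cite{CCMT}.
They constructed unstable forms of Segal's operations \cite{SegalOps} and deduced an unstable Kahn--Priddy theorem.
Our operations are of the same kind.
The new point is to use the $r$-element subsets of a configuration, with $r$ a large power of $2$.
This makes an iterated suspension divisible by $r$, up to an error whose order does not depend on $r$.
A similar independence of $r$ was found for vector bundles over configuration spaces in \cite{CCKN}.
The third result is proved by a trace computation in topological modular forms.
Its use of James--Hopf maps to study the Bousfield--Kuhn functor follows ideas of Kuhn and of Behrens and Rezk \cite{BR}.

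There are five sections.
Section \ref{sec:recall} collects the classical results on exponents.
Section \ref{sec:coverings} assigns unstable cohomotopy classes to finite coverings, and Section \ref{sec:binomial} turns these classes into operations on homotopy groups.
The upper bounds are deduced in Section \ref{sec:exponent}.
Section \ref{sec:eight} treats the eightfold suspension.

\section{Exponents and suspension}
\label{sec:recall}
This section reviews known material.
Spheres and homotopy groups are localized at $2$ unless we say otherwise, and $E$ denotes suspension.

\subsection{Recall: the bounds of James and Selick}

\begin{definition}[Compression]
Let $m$ be odd and let $k$ be even.
An integer $d$ \emph{compresses} $S^{m+k}$ to $S^{m}$ if, for some $N$, the $d$-th power map of $\Omega^{N+k}S^{m+k}$ factors up to homotopy through
\[\Omega^{N}E^{k}:\Omega^{N}S^{m}\to\Omega^{N+k}S^{m+k}.\]
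\end{definition}

\begin{theorem}[James, Selick, Richter]
\label{thm:JS}
Let $n\geq1$.
Put $d=4$ if $n$ is odd and $d=2$ if $n$ is even.
Then
\[d\cdot\pi_{*+2}(S^{2n+1})\subseteq E^{2}\pi_{*}(S^{2n-1}),\]
and $d$ compresses $S^{2n+1}$ to $S^{2n-1}$.
\end{theorem}

For $d=4$ see \cite{James,Course}, and for $d=2$ see \cite{Selick,Richter}.
Write $e(n)=\lceil 3n/2\rceil$, so that $d=2^{e(n)-e(n-1)}$.
Iteration gives the following, since $S^{1}$ has no higher homotopy groups.

\begin{corollary}
\label{cor:JS}
Let $x\in\pi_{2n+1+s}(S^{2n+1})$ with $s>0$, and let $0\leq k\leq n$.
Then $2^{e(n)-e(k)}x$ is an iterated suspension of an element of $\pi_{2k+1+s}(S^{2k+1})$.
In particular $2^{e(n)}x=0$.
\end{corollary}

\subsection{Recall: the Kahn--Priddy operation}
In this subsection we do not localize.
Let $Z$ be a finite complex and let $\pi^{0}(Z)=\{Z_{+},S^{0}\}$ be its stable cohomotopy ring.
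A finite covering $S\to Z$ has a class $[S]\in\pi^{0}(Z)$, given by its transfer.
By \cite{SegalOps,KP} there is a natural function $J:\pi^{0}(Z)\to\{Z_{+},\RP^{\infty}_{+}\}$ with the following properties.
\begin{enumerate}[(i)]
\item
$J[S]$ is the transfer of the covering of unordered pairs of distinct points in the fibers of $S$, followed by the map classifying the double covering by ordered pairs.
\item
$J(x+y)=J(x)+J(y)+i(xy)$, where $i:S^{0}\to\RP^{\infty}_{+}$ is the inclusion of a point.
\item
The transfer $\RP^{\infty}_{+}\to S^{0}$ sends $J(x)$ to $x^{2}-x$.
\end{enumerate}
We also use Toda's theorem \cite{Toda} that the identity of $\Sigma^{\infty}\RP^{2n}$ has order $2^{\varphi(2n)}$.

\begin{lemma}
\label{lem:stable}
Let $m\geq3$ be odd and let $Z$ be a connected finite complex.
Let $S\to Z$ be a covering with $q$ sheets that admits a map $S\to\R^{m}$ injective on each fiber.
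Then $2^{\varphi(m-1)}([S]-q)\in\pi^{0}(Z)$ has odd order.
\end{lemma}
\begin{proof}
Using the stable splitting $\RP^{\infty}_{+}\simeq S^{0}\vee\RP^{\infty}$, write $J=(c,\bar J)$.
By (ii), $\bar J$ is additive and $c(x+y)=c(x)+c(y)+xy$.
By (iii), $\bar J(y)=0$ implies $y^{2}-y=2c(y)$.

Suppose that $\bar J(y)=0$ and $2y=0$.
Then $0=c(2y)=2c(y)+y^{2}=2y^{2}-y=-y$.
So the kernel of $\bar J$ has no element of order $2$.

The element $[S]-q$ has degree zero and therefore has finite order.
By (i), $\bar J([S]-q)=\bar J[S]$ factors through $\RP^{m-1}$, because the double covering in question is classified by the direction of the line through the two points.
By Toda's theorem, $2^{\varphi(m-1)}([S]-q)$ lies in the kernel of $\bar J$.
\end{proof}

\section{Coverings and unstable cohomotopy}
\label{sec:coverings}
We now repeat the construction of $[S]$ on a sphere of finite dimension.
The point is that the dimension required does not depend on the dimension of the base.

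\subsection{Embedded coverings}

\begin{notation}
For $a\geq2$ put
\[h_{a}(Z)=[\Sigma^{a}Z_{+},S^{a}].\]
This is the abelian group of free homotopy classes of maps $Z\to\Omega^{a}S^{a}$.
Suspension gives homomorphisms $h_{a}(Z)\to h_{a+1}(Z)$, and we often keep the same name for the image of a class.
The pointwise smash product gives a pairing $h_{a}(Z)\times h_{b}(Z)\to h_{a+b}(Z)$.
It is additive in each variable, since any suspension coordinate may be used for addition.
\end{notation}

\begin{definition}[Embedded covering]
An \emph{embedding} of a finite covering $S\to Z$ in $\R^{a}$ is a continuous map $u:S\to\R^{a}$ that is injective on each fiber.
Collapsing onto small disjoint cubes around the points of each fiber gives a map $\Sigma^{a}Z_{+}\to\Sigma^{a}S_{+}$.
Its composite with the projection to $S^{a}$ is denoted by $[S,u]\in h_{a}(Z)$.
\end{definition}

The class $[S,u]$ is natural in $Z$, and it is unchanged by a homotopy of $u$ through embeddings.
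It is also clear that
\[E[S,u]=[S,(u,0)],\qquad [S,u]\cdot[S',u']=[S\times_{Z}S',u\times u'].\]

\begin{lemma}
\label{lem:embedded}
Let $u$ be an embedding of $S$ in $\R^{a}$.
\begin{enumerate}[(a)]
\item
If $v$ is an embedding of $S$ in $\R^{b}$, then $[S,u]=[S,v]$ in $h_{a+b}(Z)$.
\item
If $S=S'\sqcup S''$ as a covering, then $[S,u]=[S',u]+[S'',u]$ in $h_{a+1}(Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The linear homotopies from $(u,0)$ to $(u,v)$ and from $(u,v)$ to $(0,v)$ pass through embeddings.
So does a homotopy from $(0,v)$ to $(v,0)$ given by a path of linear injections $\R^{b}\to\R^{a+b}$.
This proves (a).
For (b), move $S'$ to height $1$ and $S''$ to height $-1$ in the last coordinate.
\end{proof}

\subsection{Coverings of configuration spaces}
\label{sub:config}
From here to the end of Section \ref{sec:binomial}, fix an odd integer $m\geq3$ and an integer $r\geq1$.
Put
\[a=2rm,\qquad M=m+2a=(4r+1)m.\]
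Let $B_{q}$ be the space of $q$-element subsets of $\R^{m}$.
It is a connected manifold of dimension $qm$, homotopy equivalent to a finite complex.

\begin{definition}[Subsets and pointed subsets]
For $0\leq i\leq r$, let $C_{i}\to B_{q}$ be the covering whose fiber over a configuration is its set of $i$-element subsets $I$.
Let $P_{i}\to B_{q}$ be the covering whose fiber is the set of pairs $(I,x)$ with $x\in I$.
\end{definition}

Remembering only $I$, or only $(I,x)$, maps these coverings to manifolds of dimension $im\leq rm$, injectively on fibers.
By Whitney's theorem, $C_{i}$ and $P_{i}$ have embeddings in $\R^{a}$, for every $q$.
By Lemma \ref{lem:embedded}(a) they have well defined classes
\[[C_{i}],[P_{i}]\in h_{2a}(B_{q}).\]
The covering $C_{1}$ also has its tautological embedding in $\R^{m}$.
We write $\tau_{q}\in h_{m}(B_{q})$ for the corresponding class.

\begin{lemma}
\label{lem:product}
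For $0\leq i<r$ we have, in $h_{M}(B_{q})$,
\[(\tau_{q}-q)\cdot[C_{i}]=[P_{i+1}]+[P_{i}]-q[C_{i}].\]
\end{lemma}
\begin{proof}
A point $(x,I)$ of $C_{1}\times_{B_{q}}C_{i}$ determines $(I\cup\{x\},x)$ if $x\notin I$, and $(I,x)$ if $x\in I$.
Thus $C_{1}\times_{B_{q}}C_{i}\cong P_{i+1}\sqcup P_{i}$.
The product embedding takes values in $\R^{m+a}$.
Apply Lemma \ref{lem:embedded}(b), and then use Lemma \ref{lem:embedded}(a) to compare with embeddings in $\R^{a}$.
In the same way $1\cdot[C_{i}]=[C_{i}]$.
\end{proof}

\begin{lemma}
\label{lem:error}
For $0\leq i\leq r$ and all $q$, the class $[P_{i}]-i[C_{i}]\in h_{M}(B_{q})$ is annihilated by $2^{\varphi(m-1)}$.
\end{lemma}
\begin{proof}
Choose an embedding $u$ of $C_{i}$ in $\R^{a}$ and form the composite
\[g:\Sigma^{a}(B_{q})_{+}\to\Sigma^{a}(C_{i})_{+}\to\Sigma^{a}(B_{i})_{+},\]
where the second map remembers $I$.
Since $M>a$, precomposition with $\Sigma^{M-a}g$ is a homomorphism $g^{*}:h_{M}(B_{i})\to h_{M}(B_{q})$.

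Clearly $g^{*}(1)=[C_{i}]$.
Represent $\tau_{i}$ using $m$ of the coordinates not used by $u$.
Then $g^{*}(\tau_{i})$ is the class of $P_{i}$ with the embedding $(u,x)$ in $\R^{a+m}$, and this is $[P_{i}]$ by Lemma \ref{lem:embedded}(a).
Hence $[P_{i}]-i[C_{i}]=g^{*}(\tau_{i}-i)$.

As $\dim B_{i}\leq rm\leq M-2$, the Freudenthal theorem identifies $h_{M}(B_{i})$ with $\pi^{0}(B_{i})_{(2)}$.
There $\tau_{i}-i$ is annihilated by $2^{\varphi(m-1)}$, by Lemma \ref{lem:stable}.
\end{proof}

\section{Binomial operations}
\label{sec:binomial}

\subsection{Passage to the loop space}
Let $Y=\Omega^{m}_{0}S^{m}$ be the component of the constant map, and let $\iota\in h_{m}(Y)$ be the class of the inclusion.
Let $\sigma:B_{q}\to B_{q+1}$ add a point to the right of a configuration, and let $B_{\infty}$ be the mapping telescope.
By Segal's theorem and group completion \cite{SegalConf,McDuffSegal}, the classes $\tau_{q}-q$ assemble to a map $B_{\infty}\to Y$ that is an isomorphism on $\Z_{(2)}$-homology.

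\begin{lemma}
\label{lem:limit}
The restriction $h_{b}(Y)\to\varprojlim_{q}h_{b}(B_{q})$ is surjective for all $b\geq2$, and it is bijective for odd $b$.
\end{lemma}
\begin{proof}
The map $B_{\infty}\to Y$ becomes a $2$-local equivalence after suspension, so $h_{b}(Y)=h_{b}(B_{\infty})$.
Now use the Milnor exact sequence.
For odd $b$ the groups $[\Sigma^{b+1}(B_{q})_{+},S^{b}]$ are finite, so their ${\varprojlim}^{1}$ vanishes.
\end{proof}

\begin{construction}
We use polynomials in a variable $T$, modulo $T^{r+1}$.
On $B_{q}$ put
\[C(T)=\sum_{i=0}^{r}[C_{i}]T^{i},\qquad P(T)=\sum_{i=0}^{r}[P_{i}]T^{i},\qquad D(T)=P(T)-TC'(T).\]
Sorting subsets according to the role of the added point gives
\[\sigma^{*}C_{i}\cong C_{i}\sqcup C_{i-1},\qquad\sigma^{*}P_{i}\cong P_{i}\sqcup P_{i-1}\sqcup C_{i-1}.\]
By Lemma \ref{lem:embedded}, we obtain
\[\sigma^{*}C=(1+T)C,\qquad\sigma^{*}P=(1+T)P+TC,\qquad\sigma^{*}D=(1+T)D.\]
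So the polynomials $(1+T)^{-q}C$ and $(1+T)^{-q}D$ are compatible as $q$ varies.
By Lemma \ref{lem:limit} they are the restrictions of polynomials
\[c(T)=\sum_{i=0}^{r}c_{i}T^{i},\quad c_{i}\in h_{2a}(Y),\qquad\delta(T)=\sum_{i=0}^{r}\delta_{i}T^{i},\quad\delta_{i}\in h_{M}(Y).\]
We choose $c_{0}=1$.
Over a point of $B_{q}$ we have $C(T)=(1+T)^{q}$, so $c_{i}$ has degree zero for $i\geq1$.
\end{construction}

\begin{proposition}
\label{prop:identity}
We have $2^{\varphi(m-1)}\delta(T)=0$ and, with coefficients in $h_{M}(Y)$,
\begin{equation}
\label{eq:identity}
T\,\iota\cdot c(T)=(1+T)\bigl(\delta(T)+Tc'(T)\bigr).
\end{equation}
\end{proposition}
\begin{proof}
Since $M$ is odd, Lemma \ref{lem:limit} allows us to check both statements on each $B_{q}$.
The first follows from Lemma \ref{lem:error}.
For the second, Lemma \ref{lem:product} gives
\[T(\tau_{q}-q)\cdot C=(1+T)P-qTC=(1+T)D+(1+T)TC'-qTC.\]
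Multiply by $(1+T)^{-q}$.
The last two terms become $(1+T)Tc'$ by the product rule.
\end{proof}

\subsection{Dividing the suspension by $r$}

\begin{theorem}
\label{thm:divide}
Let $m\geq3$ be odd, let $r\geq1$ and let $M=(4r+1)m$.
For every $s>0$ there is a homomorphism $\gamma_{r}:\pi_{m+s}(S^{m})\to\pi_{M+s}(S^{M})$ such that
\[2^{\varphi(m-1)}\bigl(E^{M-m}x-r\gamma_{r}(x)\bigr)=0\qquad\text{for all }x\in\pi_{m+s}(S^{m}).\]
\end{theorem}
\begin{proof}
The class $c_{r}$ gives a map $Y\to\Omega^{M}_{0}S^{M}$.
Define $\gamma_{r}$ to be $(-1)^{r-1}$ times the induced homomorphism on $\pi_{s}$.

Let $f:S^{s}\to Y$ represent $x$, and pull back \eqref{eq:identity} along $f$.
For $i\geq1$, both $f^{*}\iota$ and $f^{*}c_{i}$ have degree zero.
They are therefore represented by maps sending the base point of $S^{s}$ to the constant map.
Their product factors through the reduced diagonal $S^{s}\to S^{s}\wedge S^{s}$, and so it vanishes.
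Since $f^{*}(\iota\cdot c_{0})=E^{M-m}x$, we get
\[\frac{T}{1+T}\,E^{M-m}x=f^{*}\delta(T)+T\,f^{*}c'(T).\]
The coefficient of $T^{r}$ reads $(-1)^{r-1}E^{M-m}x=f^{*}\delta_{r}+r\,f^{*}c_{r}$.
By Proposition \ref{prop:identity}, $2^{\varphi(m-1)}$ annihilates $f^{*}\delta_{r}$.
\end{proof}

\section{Exponents of odd spheres}
\label{sec:exponent}

\begin{notation}
For $k\geq1$ put
\[t(k)=e(k)-\varphi(2k)\geq0,\qquad M(k)=(2^{t(k)+2}+1)(2k+1).\]
Thus $2^{t(k)}$ is the ratio between Selick's bound and the conjectured bound for $S^{2k+1}$.
\end{notation}

\subsection{The conjectured bound after finitely many suspensions}

\begin{theorem}
\label{thm:finite}
For all $k\geq1$, all $s>0$ and all $N\geq M(k)$, the image of the iterated suspension
\[\pi_{2k+1+s}(S^{2k+1})\to\pi_{N+s}(S^{N})\]
is annihilated by $2^{\varphi(2k)}$.
\end{theorem}
\begin{proof}
It is enough to treat $N=M(k)$.
Apply Theorem \ref{thm:divide} with $m=2k+1$ and $r=2^{t(k)}$.
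Since $\gamma_{r}$ is a homomorphism,
\[2^{\varphi(2k)}E^{N-m}x=2^{\varphi(2k)+t(k)}\gamma_{r}(x)=\gamma_{r}(2^{e(k)}x).\]
The right hand side is zero by Corollary \ref{cor:JS}.
\end{proof}

\subsection{The new exponent}

\begin{theorem}
\label{thm:exponent}
If $2n+1\geq M(k)$, then $2^{e(n)-t(k)}$ annihilates $\pi_{2n+1+s}(S^{2n+1})$ for all $s>0$.
\end{theorem}
\begin{proof}
Take $x$ in this group.
By Corollary \ref{cor:JS}, $2^{e(n)-e(k)}x$ comes from $S^{2k+1}$.
By Theorem \ref{thm:finite}, it is annihilated by $2^{\varphi(2k)}$.
\end{proof}

\begin{example}
We have $t(3)=2$ and $M(3)=119$.
So Selick's bound can be divided by $4$ for every odd sphere from $S^{119}$ on.
\end{example}

\begin{corollary}
\label{cor:exponent}
If $l\geq1$ and $2n+1\geq(4^{l+1}+1)(8l+1)$, then the exponent of $S^{2n+1}$ divides $2^{\lceil3n/2\rceil-2l}$.
In particular the exponent is $O(2^{3n/2}\log n/n)$.
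\end{corollary}
\begin{proof}
Take $k=4l$, so that $e(k)=6l$, $\varphi(2k)=4l$ and $t(k)=2l$.
If $l$ is as large as the hypothesis allows, then $l=O(\log n)$ and $2n+1<(4^{l+2}+1)(8l+9)$.
Hence $4^{-l}=O(\log n/n)$.
\end{proof}

\section{The eightfold suspension}
\label{sec:eight}
By Theorem \ref{thm:JS}, $2^{6k}$ compresses $S^{m+8k}$ to $S^{m}$ for every odd $m$.
On the other hand $\varphi(2n+8k)=\varphi(2n)+4k$, which suggests that $2^{4k}$ might be enough.
The main result of this section shows that it is not.
Let $\nu$ denote the $2$-adic valuation.

\begin{theorem}
\label{thm:lower}
Let $k\geq1$.
For all sufficiently large odd $m$, every integer $d$ that compresses $S^{m+8k}$ to $S^{m}$ satisfies
\[\nu(d)\geq4k+2-\min(3,\nu(k)).\]
\end{theorem}

\begin{corollary}
\label{cor:64}
For all sufficiently large odd $m$, an integer $d$ compresses $S^{m+8}$ to $S^{m}$ if and only if $64$ divides $d$.
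\end{corollary}

The corollary is the case $k=1$ together with Theorem \ref{thm:JS}.
To prove the theorem, we show that a compression makes $d$ divisible by an Euler class on the fourth Goodwillie layer, and then we take the trace of the quotient.

\subsection{Recall: the Goodwillie tower and topological modular forms}
Let $G=\Sigma_{4}$ and let $\rho$ be its real permutation representation of dimension $4$.
Let $\Pi$ be the order complex of the proper nontrivial partitions of $\{1,2,3,4\}$.
It is a connected graph with $H_{1}(\Pi)$ of rank $6$.
The fourth derivative $\partial$ of the identity functor is the Spanier--Whitehead dual of $\Sigma\Pi^{\diamond}$, where $\diamond$ denotes unreduced suspension \cite{Johnson,AM}.
So the fourth layer of the Goodwillie tower of $S^{m}$ is $\Omega^{\infty}(X_{m})_{hG}$, where
\[X_{m}=\partial\wedge S^{m\rho}.\]

Let $L$ be $K(2)$-localization, and let $\Phi$ be the Bousfield--Kuhn functor from pointed spaces to $K(2)$-local spectra \cite{Kuhn}.
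It preserves finite homotopy limits, and $\Phi\Omega^{\infty}\simeq L$.
Put $R=L\,\tmf$.
Let $\EE$ be the Morava $E$-theory of the curve $y^{2}+y=x^{3}$ over $\mathbb{F}_{4}$, which is a commutative $R$-algebra.
We use the following results.
\begin{enumerate}[(F1)]
\item
For odd $m$, the map $\Phi(S^{m})\to\Phi(P_{4}S^{m})$ is an equivalence \cite{AM}.
\item
For a $K(2)$-local spectrum $A$ with $G$-action, the norm $L(A_{hG})\to A^{hG}$ is an equivalence \cite{HoveySadofsky}.
For a finite group $H$, the spectrum $L\Sigma^{\infty}BH_{+}$ is $K(2)$-locally dualizable \cite{HoveyStrickland}.
By induction on equivariant cells, so is $L(X_{m})_{hG}$.
\item
String bundles are $\tmf$-orientable \cite{AHR}.
\item
The image of $\pi_{24k}\tmf$ in modular forms is contained in the span of $\frac{24}{\gcd(24,k)}\Delta^{k}$ and the multiples of $c_{4}$ \cite[Proposition 4.6]{Hopkins}, \cite{BrunerRognes}.
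The ring $\pi_{*}R$ is the completion of $\pi_{*}\tmf[\Delta^{-8}]$ at $(2,c_{4})$, and the smash product of $R$ with a finite complex of type $2$ has finite homotopy groups \cite{TMF}.
\item
Let $\mathcal{C}_{*}$ be the character ring of Hopkins, Kuhn and Ravenel \cite{HKR}.
It is faithfully flat over $\EE_{*}[1/2]$.
For a finite genuine $G$-spectrum $X$,
\[\mathcal{C}_{*}\otimes_{\EE_{*}}\pi_{*}(\EE\wedge X)^{hG}\cong\bigoplus_{[\alpha]}\mathcal{C}_{*}\otimes H_{*}(X^{\alpha};\mathbb{Q})^{C(\alpha)}.\]
Here $[\alpha]$ runs over the conjugacy classes of homomorphisms $\Z_{2}^{2}\to G$, the spectrum $X^{\alpha}$ is the geometric fixed point spectrum of the image of $\alpha$, and $C(\alpha)$ is the centralizer of that image.
A class in $\EE^{*}(BG)$ acts on the summand $[\alpha]$ by its character at $\alpha$.
\end{enumerate}

\begin{lemma}
\label{lem:modular}
Suppose that the image in $\EE_{24k}$ of an element of $\pi_{24k}R$ is $2^{v}$ times a unit.
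Then $v\geq3-\min(3,\nu(k))$.
\end{lemma}
\begin{proof}
The curve $y^{2}+y=x^{3}$ over $W(\mathbb{F}_{4})$ defines a continuous ring homomorphism $\EE_{*}\to W(\mathbb{F}_{4})[u^{\pm1}]$.
It sends $c_{4}$ to zero and $\Delta$ to a unit.
By (F4) and continuity, it sends the image of $\pi_{24k}R$ into the multiples of $8/\gcd(8,k)$.
\end{proof}

\begin{lemma}
\label{lem:thom}
The bundle $8\rho$ over $BG$ is $R$-orientable.
\end{lemma}
\begin{proof}
Let $c_{1},c_{2}$ be the Chern classes of $\rho\otimes\mathbb{C}$.
Since $2c_{1}=0$, the bundle $4\rho$ is spin, with $\frac12p_{1}(4\rho)=-2c_{2}-c_{1}^{2}$.
The group $H^{4}(BG;\Z)\cong\Z/12\oplus\Z/2$ has exponent $12$, so $24\rho$ is string.
By (F3), three times the obstruction to orienting $8\rho$ is zero.
This obstruction lies in the group of maps from $BG$ to the simply connected cover of $BGL_{1}R$, which is a $\Z_{(2)}$-module.
So it is zero.
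\end{proof}

\begin{notation}
Fix such an orientation.
It identifies $R\wedge X_{m+8}$ with $\Sigma^{32}R\wedge X_{m}$ as an $R$-module with $G$-action.
The map $\Sigma^{8}X_{m}\to X_{m+8}$ induced by the diagonal $S^{8}\to S^{8\rho}$ then becomes multiplication by an Euler class $\epsilon\in R^{24}(BG)$.

Give $BG$ a cell structure with finite skeleta.
For a spectrum $A$ with $G$-action, write $\Gamma_{b}(A)$ for its spectrum of sections over the $b$-skeleton.
For $\mu\in\{1,3,5,7\}$ put
\[N_{\mu}=(R\wedge X_{\mu})^{hG}.\]
By (F2) this is a dualizable $K(2)$-local $R$-module.
It is the homotopy limit of the modules $\Gamma_{b}(R\wedge X_{\mu})$, and we denote the restriction maps by $\res_{b}$.
\end{notation}

\subsection{Reduction to the fourth layer}

\begin{proposition}
\label{prop:detect}
Let $b\geq1$.
For all odd $m>b+1$ there are maps
\[L(X_{m})_{hG}\xrightarrow{\ \kappa_{m}\ }\Phi(S^{m})\xrightarrow{\ \beta_{m}\ }\Gamma_{b}(R\wedge X_{m})\]
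whose composite is given by the unit of $R$, the norm and restriction.
The maps $\beta_{m}$ carry the suspension $\Sigma^{8}\Phi(S^{m})\to\Phi(S^{m+8})$ to multiplication by $\epsilon$.
\end{proposition}
\begin{proof}
The map $\kappa_{m}$ comes from (F1) and the inclusion of the fourth layer in $P_{4}S^{m}$.

Put $j=b+1$, and let $\Conf$ be the space of ordered configurations of four points in $\R^{j}$.
For connected $Z$ there is a natural James--Hopf map \cite{CMT}
\[\Omega^{j}\Sigma^{j}Z\to\Omega^{\infty}\Sigma^{\infty}(\Conf_{+}\wedge_{G}Z^{\wedge4}).\]
On the fourth filtration of the configuration model it is the projection to the filtration quotient.
Its target is a homogeneous functor of degree $4$.
By \cite{Goodwillie} it factors through the fourth stage of the tower of $\Omega^{j}\Sigma^{j}$, and on the fourth layer it is induced by a map of spectra with $G$-action
\[\theta:\Sigma^{-j}X_{j}\to\Sigma^{\infty}\Conf_{+}.\]

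The homology of the source of $\theta$ is free of rank $6$ and lies in degree $3(j-1)$.
The homology of the target is free and lies in degrees $i(j-1)$ for $0\leq i\leq3$.
Its top group has rank $6$ and is spanned by iterated Browder brackets, which are the Hurewicz images of the corresponding Whitehead products \cite{CLM}.
We claim that $\theta$ is an isomorphism in this top degree.
Take $Z$ to be a wedge of four spheres.
The Whitehead products involving each summand once lie in the fourth cross effect.
The third stage of the tower has trivial fourth cross effect, so in the fourth stage these products come from the fourth layer.
The James--Hopf map sends their Hurewicz images to the Browder brackets in $H_{*}(\Conf)$.
Hence $\theta$ is onto in the top degree, and the claim follows by comparing ranks.

The cofiber $Q$ of $\theta$ is therefore a finite spectrum with cells of dimension at most $2(j-1)$.
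The function spectrum from $Q$ to $\Sigma^{1-j}X_{j}$ has no homotopy below degree $j$.
Since $j>b$, the connecting map $Q\to\Sigma^{1-j}X_{j}$ is null over the $b$-skeleton of $BG$.
So $\theta$ has a retraction over this skeleton.

Now take $Z=S^{m-j}$ and apply $\Sigma^{j}\Phi$ to the James--Hopf map.
Define $\beta_{m}$ by following the result with the norm, the restriction to the $b$-skeleton, the retraction smashed with $\Sigma^{j}S^{(m-j)\rho}$, and the unit of $R$.
Naturality of the norm identifies $\beta_{m}\kappa_{m}$.
Finally, a natural transformation of reduced functors commutes with the assembly maps $\Sigma^{8}F(Z)\to F(\Sigma^{8}Z)$.
For $\Omega^{j}\Sigma^{j}$ the assembly map is adjoint to the suspension.
For the target of the James--Hopf map it is induced by the diagonal $S^{8}\to S^{8\rho}$.
This gives the last statement.
\end{proof}

\begin{proposition}
\label{prop:divisible}
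Suppose that $d$ compresses $S^{m+8k}$ to $S^{m}$ for infinitely many $m\equiv\mu\pmod 8$.
Then there is a map of $R$-modules $g:\Sigma^{24k}N_{\mu}\to N_{\mu}$ with $\epsilon^{k}g=d$.
\end{proposition}
\begin{proof}
Given $b$, choose such an $m$ with $m>b+1$.
Applying $\Phi$ to the compression gives a map $\psi:\Phi(S^{m+8k})\to\Sigma^{8k}\Phi(S^{m})$ whose composite with the suspension is $d$.
By Proposition \ref{prop:detect},
\[d\cdot\beta_{m+8k}\kappa_{m+8k}=\epsilon^{k}\cdot\beta_{m}\psi\kappa_{m+8k}.\]
Extend both sides $R$-linearly, and use the norm equivalence and the Thom isomorphisms.
We obtain an element
\[g_{b}\in\pi_{24k}\Hom_{R}\bigl(N_{\mu},\Gamma_{b}(R\wedge X_{\mu})\bigr)\qquad\text{with}\qquad\epsilon^{k}g_{b}=d\cdot\res_{b}.\]

These function spectra are dualizable $K(2)$-local $R$-modules.
Each is the homotopy limit of its smash products with generalized Moore spectra of type $2$ \cite{HoveyStrickland}, and those have finite homotopy groups by (F4).
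So their homotopy groups are naturally profinite.
For each $b$ the solutions $g_{b}$ form a nonempty compact set, and hence there is a compatible system of solutions.
The ${\varprojlim}^{1}$ of a tower of profinite groups vanishes, so this system determines the required map $g$.
\end{proof}

\subsection{The trace}
Let $V\subset G$ be the normal Klein four group.
The six surjections $\Z_{2}^{2}\to V$ are conjugate in $G$.
Let $\omega$ be one of them.

\begin{lemma}
\label{lem:rank}
For odd $\mu$ and $X=X_{\mu}$, the only nonzero summand in (F5) is the one indexed by $\omega$.
It is free of rank $2$, on generators of the same degree.
\end{lemma}
\begin{proof}
Let $A$ be the image of $\alpha$.
Up to a shift, $H_{*}(X^{\alpha};\mathbb{Q})$ is the tensor product of the dual of $\widetilde H_{*}(\Pi^{A};\mathbb{Q})$ with the reduced homology of the sphere $(S^{\mu\rho})^{A}$.
We go through the conjugacy classes of abelian $2$-subgroups.

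If $A$ is $\langle(12)\rangle$, $\langle(12),(34)\rangle$ or $\langle(1234)\rangle$, then $\Pi^{A}$ is a tree with five, three or one vertices.
These subgroups contribute nothing.

If $A=\langle(12)(34)\rangle$, then $\Pi^{A}$ has three contractible components, containing the partitions $12|34$, $13|24$ and $14|23$.
The element $(13)(24)$ centralizes $A$ and preserves each component.
It interchanges the two factors of $(S^{\mu\rho})^{A}=S^{\mu}\wedge S^{\mu}$, with degree $-1$.
So there are no invariants.

If $A$ is trivial, the previous paragraph and the Lefschetz formula show that each nontrivial element of $V$ has trace $-2$ on $H_{1}(\Pi)$.
This group has rank $6$, so it has no $V$-invariants.
As $V$ preserves the orientation of $\rho$, the summand vanishes.

If $A=V$, then $\Pi^{A}$ consists of three points.
The centralizer is $V$, and it acts trivially on $\Pi^{V}$ and on $(S^{\mu\rho})^{V}$.
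This summand has rank $2$.
\end{proof}

\begin{lemma}
\label{lem:euler}
Let $\mathcal{D}_{*}\subset\mathcal{C}_{*}$ be the image of $\EE^{*}(BV)$ under the character at $\omega$.
Then $\mathcal{D}_{*}$ is finite over $\EE_{*}$, and $\epsilon(\omega)$ is $16$ times a unit of $\mathcal{D}_{*}$.
\end{lemma}
\begin{proof}
The first statement holds because $\EE^{*}(BV)$ is finite over $\EE_{*}$.
The class $\epsilon$ is an Euler class of eight copies of the reduced permutation representation.
Restricted to $V$, this bundle is the sum of four copies of each of the three nontrivial complex characters.
Two Thom classes differ by a unit.
So $\epsilon$ restricts to a unit multiple of $(x_{1}x_{2}x_{3})^{4}$, where the $x_{i}\in\EE^{0}(BV)$ are the Euler classes of these characters.

Since $\omega$ is surjective, the $x_{i}(\omega)$ are the coordinates of the three nonzero points of a level $2$ structure on the formal group \cite{HKR}.
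Thus $[2](x)$ is a unit multiple of $x\prod_{i}(x-x_{i}(\omega))$.
Comparing coefficients of $x$ shows that $\prod_{i}x_{i}(\omega)$ is $2$ times a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Odd power maps are equivalences, so we may assume that $d$ is a power of $2$.
Only finitely many powers of $2$ violate the stated inequality.
It is therefore enough to prove the inequality when a fixed $d$ compresses $S^{m+8k}$ to $S^{m}$ for infinitely many $m$ in one residue class $\mu$ modulo $8$.

Let $g$ be the map of Proposition \ref{prop:divisible}.
As $N_{\mu}$ is dualizable, $g$ has a trace in $\pi_{24k}R$.
Let $z$ be the image of this trace in $\EE_{24k}$.
By (F2), the base change of $N_{\mu}$ to $\EE$ is the perfect $\EE$-module $(\EE\wedge X_{\mu})^{hG}$, and $z$ is the trace of the induced map.
We can compute it on homotopy groups after extending scalars to $\mathcal{C}_{*}$.
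By Lemma \ref{lem:rank} we then have a free module of rank $2$, on which $\epsilon$ acts by the invertible scalar $\epsilon(\omega)$.
So $g$ acts by $d\,\epsilon(\omega)^{-k}$, and Lemma \ref{lem:euler} gives
\[z=\pm2d\,\epsilon(\omega)^{-k}=2^{\nu(d)+1-4k}w\]
for a unit $w$ of $\mathcal{D}_{*}$.

This equation shows that $w$ lies in $\EE_{*}[1/2]$.
Both $w$ and $w^{-1}$ are integral over $\EE_{*}$, and $\EE_{0}$ is a regular local ring, so $w$ is a unit of $\EE_{*}$.
Lemma \ref{lem:modular} now gives $\nu(d)+1-4k\geq3-\min(3,\nu(k))$.
\end{proof}

\begin{remark}
Theorem \ref{thm:lower} does not contradict the conjecture of Barratt and Mahowald, because it concerns compression to a large sphere.
It also does not determine the asymptotic cost of compression as $k$ grows.
The gain in Section \ref{sec:exponent} comes from a different source.
It uses only the known compressions, and then bounds the order of the compressed class on the original sphere.
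\end{remark}

\end{document}
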